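\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tD}{\widetilde{\Delta}}
\newcommand{\ev}[1]{[\![ #1 ]\!]}

\begin{document}

\begin{center}
{\LARGE \bf Spacetime foam from a matrix model of D1 branes}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{0.5cm}

\begin{abstract}
We obtain the K\"ahler spacetime foam of four dimensional conformal gravity as the planar limit of a matrix model. Stacks of $N_i$ D1 branes on the twistor lines of arbitrary points $p_i\in\C^2$ are modelled by a Gaussian integral over pairs of commuting matrices with joint eigenvalues $p_i$. We prove that the effective action of a probe brane converges to the K\"ahler potential of the asymptotically flat, scalar-flat metric on $\C^2$ blown up at these points, with K\"ahler moduli $g_sN_i$. This gives a formula for the metric, and for the meromorphic volume form on twistor space, for every configuration of centres. Formulae were previously available for collinear centres. In that case we evaluate the integral and recover LeBrun's metrics.
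\end{abstract}

\tableofcontents

\section{Introduction}

A sum over topologies is one of the oldest proposals for the short distance structure of gravity \cite{hawking}. Topological strings suggest that such a spacetime foam should have a second description in terms of discrete objects, with the sizes of the bubbles quantised in units of the string coupling \cite{inov}. For conformal gravity in four dimensions, the proposed objects are the D1 branes of the B model on twistor space \cite{witten,nov}. A stack of branes on the twistor line of a point of $\C^2$ should blow up that point.

Hartnoll and Policastro \cite{hp} established one direction of this correspondence. Let $M$ be a blowup of $\C^2$ with a K\"ahler form $k$ that is scalar-flat, or equivalently conformally anti-self-dual. Its twistor space $Z$ carries a meromorphic 3-form $\Omega$ with double poles along two copies $D$ and $\bar D$ of $M$ \cite{pontecorvo}. They showed that the periods of $\Omega$, which measure D1 brane charge, are the K\"ahler moduli of $M$. They wrote down $\Omega$ when the blown up points lie on a complex line, using LeBrun's explicit solutions \cite{lebrun}, and suggested that the moduli are therefore quantised.

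The other direction starts from the branes and asks for the geometry. Costello, Paquette and Sharma \cite{cps} carried this out for a single stack, whose backreaction gives the Burns metric on the one point blowup. For parallel stacks in $\C^3$ the Beltrami differentials may simply be added \cite{bg}. Twistor lines are not parallel, and the twistor problem with several centres is known to be more subtle \cite{heuveline}. On the geometric side, LeBrun proved that the metrics exist for nearly collinear points \cite{lebrunbimer}, gluing methods apply to small blowups \cite{ap}, and Yao has recently proved uniqueness in each K\"ahler class \cite{yao}. We know of no formula for the metric or for $\Omega$ at a general configuration of points.

In this paper we give such a formula, for any number of stacks with any positions and charges. Let $(B_1,B_2)$ be commuting diagonalisable matrices having joint eigenvalue $p_i$ with multiplicity $N_i$, and average over all such pairs with the weight $\exp(-\Tr B_\alpha^\dagger B_\alpha/g_s)$. We prove that
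\begin{equation}\label{eq:intro}
u(x)=|x|^2+\lim\, g_s\Big\langle \log\det\sum_{\alpha=1}^2(B_\alpha-x_\alpha)^\dagger(B_\alpha-x_\alpha)\Big\rangle
\end{equation}
is the potential of the scalar-flat K\"ahler metric on the blowup at the $p_i$. The limit is $g_s\to0$ with $g_sN_i$ fixed, and no smallness assumption is made on $g_sN_i$. The blowups appear already at finite $N_i$, where their areas are exactly $2\pi g_sN_i$. The field equation appears in the limit, as a loop equation. Existence of the metric is not assumed, but follows from the construction.

We motivate the matrix integral from the zero modes of the branes, but do not derive it from the string path integral. Our results are theorems about the matrix integral.

Several ideas are borrowed. That the planar loop equations of B branes should produce the dual geometry is due to Dijkgraaf and Vafa \cite{dv}. The matrix in (\ref{eq:intro}) and the complex behind it come from the ADHM construction \cite{adhm}, which Braden and Nekrasov related to blowups of $\C^2$ \cite{bn}. We control fluctuations by using H\"ormander's estimate as a variance inequality, following Berndtsson and Cordero-Erausquin \cite{berndtsson,cordero}. The collinear computation adapts an argument of Bourgade and Dubach \cite{bd}. Gaussian ensembles of commuting matrices, with a different measure and with fluctuating eigenvalues, were studied in \cite{mccarthy}.

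In section \ref{model} we define the model and state the theorem. In section \ref{loop} we derive the scalar-flat condition from the loop equations. In section \ref{global} we show that the metric is smooth on the blowup and asymptotically flat, take the limit, and construct $\Omega$. Section \ref{collinear} treats collinear branes and section \ref{concl} is a discussion. Three estimates used in the text are proved in the appendices.

\section{D1 branes and commuting matrices}\label{model}

\subsection{The matrix integral}

The twistor space of $\C^2$ is the total space of $\cO(1)\oplus\cO(1)\to\CP^1$. In coordinates $(\lambda,X_1,X_2)$ the line of a point $x$ is $X_1=x_1-\lambda\bar x_2$, $X_2=x_2+\lambda\bar x_1$. It meets the divisor $D=\{\lambda=0\}$ at $x$. For $N$ branes the $x_\alpha$ become $N\times N$ matrices $B_\alpha$, and the classical equation is the vanishing of
\begin{equation}
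[X_1,X_2]=[B_1,B_2]+\lambda\mu-\lambda^2[B_1,B_2]^\dagger\,,\qquad \mu=[B_\alpha,B_\alpha^\dagger]\,.
\end{equation}
Repeated Greek indices are summed over $1,2$. We impose $[B_1,B_2]=0$ exactly, and specify where the branes meet $D$ by fixing the conjugacy class of the pair. The remaining equation $\mu=0$ is the condition for $\Tr B_\alpha^\dagger B_\alpha$ to be stationary on that class. This suggests the following definition.

Fix distinct points $p_1,\dots,p_n\in\C^2$ and positive integers $N_i$ with sum $N$. Let
\begin{equation}
\Lambda_\alpha=\diag(p_{1\alpha}1_{N_1},\dots,p_{n\alpha}1_{N_n})\,,\qquad
\cC=\{(h\Lambda_1h^{-1},h\Lambda_2h^{-1}):h\in GL(N,\C)\}\,.
\end{equation}
The stabiliser $\prod GL(N_i,\C)$ acts with determinant one on the tangent space to $\cC$ at $\Lambda$. Hence $\cC$ has an invariant holomorphic volume form $\Theta$ and an invariant measure $d\nu\propto|\Theta\wedge\bar\Theta|$. The model is
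\begin{equation}
\cZ_N=\int_\cC d\nu\,e^{-S}\,,\qquad S=\frac1{g_s}\Tr B_\alpha^\dagger B_\alpha\,,
\end{equation}
and $\langle\cdot\rangle$ denotes the normalised average. The planar limit is
\begin{equation}\label{eq:planar}
g_s\to0\,,\qquad g_sN_i\to a_i>0\,.
\end{equation}

We shall use three elementary properties of $\cC$. Firstly, for any ordering of the points, each $B\in\cC$ is unitarily conjugate to a block triangular pair
\begin{equation}\label{eq:triangular}
B_\alpha=h\Lambda_\alpha h^{-1}=\Lambda_\alpha+T_\alpha\,,
\end{equation}
where $h-1$ and $T_\alpha$ are strictly block upper triangular. Indeed, taking partial sums of eigenspaces fibres $\cC$ over a flag manifold on which $U(N)$ is transitive. The fibre is the unipotent group of such $h$, and the induced measure on it is invariant under that group. For $U(N)$ invariant integrands we may therefore take
\begin{equation}\label{eq:measure}
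d\nu=\prod\frac{d^2h_{IJ}}{\pi g_s}\,,
\end{equation}
with the product over the free entries of $h$. This fixes the normalisation of $\cZ_N$.

Secondly, the spectral projectors $P_i$ are fixed polynomials in $B$, by Lagrange interpolation. Among commuting pairs, $\cC$ is cut out by $P_iP_j=\delta_{ij}P_i$, $\Tr P_i=N_i$ and $B_\alpha=\sum_i p_{i\alpha}P_i$. It is thus a closed submanifold of $\C^{2N^2}$, and so is Stein. In (\ref{eq:triangular}) the $i$th block column of $h$ is that of $P_i$, so $\nu$ has polynomial growth. This justifies the convergence of our integrals and the integrations by parts below.

Thirdly, transposition $B_\alpha\mapsto B_\alpha^T$ preserves $\cC$ and $S$. It is an involution that takes $\nu$ to an invariant measure, so it also preserves $\nu$.

\subsection{The geometry seen by a probe}

For $x\in\C^2$ distinct from the $p_i$, define
\begin{equation}
b_\alpha=B_\alpha-x_\alpha\,,\qquad \Delta=b_\alpha^\dagger b_\alpha\,,\qquad \tD=b_\alpha b_\alpha^\dagger\,,\qquad G=\Delta^{-1}\,,\qquad \tG=\tD^{-1}\,.
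\end{equation}
The inverses exist because $x$ is not a joint eigenvalue. Now add one brane at $x$, and place it last in the ordering. Call the new column of $h$ in (\ref{eq:triangular}) $-\xi$, with $\xi\in\C^N$. The enlarged matrices are
\begin{equation}
\begin{pmatrix}B_\alpha& b_\alpha\xi\\0&x_\alpha\end{pmatrix}\,.
\end{equation}
The integral over $\xi$ is Gaussian, and gives
\begin{equation}\label{eq:probe}
\frac{\cZ_{N+1}(x)}{\cZ_N}=e^{-|x|^2/g_s}\left\langle\int\frac{d^{2N}\xi}{(\pi g_s)^N}\,e^{-\xi^\dagger\Delta\xi/g_s}\right\rangle=e^{-|x|^2/g_s}\left\langle\frac1{\det\Delta}\right\rangle\,.
\end{equation}
Writing $\tau=g_s\Tr$, we are led to introduce
\begin{equation}
u_N=|x|^2+\langle\tau(\log\Delta)\rangle\,,\qquad k_N=i\partial\bar\partial u_N\,,\qquad \Phi_N=1+\langle\tau(G)\rangle\,.
\end{equation}
Let $k_0=i\partial\bar\partial|x|^2$ and $\sigma=dx_1\wedge dx_2$. We call a form $k$ asymptotically flat if the $j$th derivatives of $k-k_0$ are $O(|x|^{-2-j})$ for all $j\geq0$.

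\vspace{0.2cm}
\noindent{\bf Theorem:} {\it Let $M$ be the blowup of $\C^2$ at any distinct points $p_1,\dots,p_n$, with exceptional curves $E_i$, and let $a_1,\dots,a_n$ be any positive numbers.
\begin{enumerate}
\item[(i)] For all $N_i$ and $g_s$, the form $k_N$ extends to an asymptotically flat K\"ahler form on $M$, with $\int_{E_i}k_N=2\pi g_sN_i$.
\item[(ii)] In the planar limit (\ref{eq:planar}), $k_N$ converges smoothly on compact subsets of $M$ to an asymptotically flat, scalar-flat K\"ahler form $k$ with $\int_{E_i}k=2\pi a_i$. On compact sets disjoint from the $E_i$, the scalar curvature of $k_N$ is $O(g_s^2)$, and $u_N$ and $\Phi_N$ converge smoothly to functions $u$ and $\Phi$ with $k=i\partial\bar\partial u$ and $k^2=\Phi k_0^2$.
\item[(iii)] The potential is the effective action of the probe: for each $x$ distinct from the $p_i$,
\begin{equation}
u(x)=-\lim g_s\log\frac{\cZ_{N+1}(x)}{\cZ_N}\,.
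\end{equation}
\item[(iv)] The meromorphic volume form on the twistor space of $(M,k)$ is
\begin{equation}\label{eq:Omega}
\Omega=\frac1{4\pi^2}\left(\frac{d\lambda}\lambda+\partial\log\Phi\right)\wedge\left(\frac\sigma\lambda-ik+\lambda\Phi\,\bar\sigma\right)\,,
\end{equation}
where $\lambda$ is a coordinate on the twistor fibres and $\partial$ acts on $M$. Its period on a three-sphere lying over $E_i$ is $a_i$.
\end{enumerate}}

Parts (i), (ii) and (iv) are proved in the next two sections, and part (iii) in Appendix \ref{fluct}.

\section{Loop equations and the scalar-flat condition}\label{loop}

\subsection{Factorisation}

The loop equations close if averages of products of traces factorise. To prove this at all values of the $a_i$ we need three estimates. We regard a pair of matrices as a $2N\times N$ matrix and write $\|\cdot\|$ for the operator norm, so that for instance $\Delta=b^\dagger b$. Constants are independent of $N_i$ and $g_s$ as long as $g_sN$ stays bounded.

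The first estimate is linear algebra (Appendix \ref{inverse}). Let $c$ be a block upper triangular pair with strictly triangular part $T$, whose diagonal blocks are scalars $q_j\in\C^2$ with $|q_j|\geq d>0$. Then
\begin{equation}\label{eq:inverse}
\det c^\dagger c\geq\prod_j|q_j|^{2N_j}\,,\qquad \|(c^\dagger c)^{-1}\|\leq\frac1{d^2}\left(1+\frac{\|T\|}d\right)^{2n-2}\,.
\end{equation}
The second says that the matrices stay bounded in the planar limit (Appendix \ref{size}):
\begin{equation}\label{eq:moments}
\langle\|B\|^m\rangle\leq C_m\qquad\text{for every }m\geq 0\,.
\end{equation}
The third bounds the variance of a smooth $U(N)$ invariant function $f$ on $\cC$, with $f$ and $\bar\partial f$ square integrable (Appendix \ref{fluct}):
\begin{equation}\label{eq:variance}
\Var f\leq g_s\,\langle|\bar\partial f|^2\rangle\,.
\end{equation}
Here $|\bar\partial f|^2$ is computed in the metric induced from $\C^{2N^2}$. It is at most $\sum|\partial f/\partial\bar B_{\alpha IJ}|^2$ for any extension of $f$ off $\cC$.

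By a word we mean a product of the matrices $b_\alpha$, $b_\alpha^\dagger$, $G$ and $\tG$, and we abbreviate $\ev{w}=\langle\tau(w)\rangle$. Let $x$ range over a compact set that avoids the $p_i$. Applying (\ref{eq:inverse}) to $B$ and to $B^T$ shows that each word is bounded in norm by a polynomial in $\|B\|$. By (\ref{eq:moments}), $\ev w$ is then bounded.

The gradient of $\Tr w$ with respect to $\bar B_\alpha$ is a finite sum of words. Hence $|\bar\partial\tau(w)|^2$ is at most $g_s^2N$ times a polynomial in $\|B\|$, and (\ref{eq:variance}) gives $\Var\tau(w)=O(g_s^2)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:factor}
\langle\tau(w)\tau(w')\rangle\simeq\ev w\,\ev{w'}\,,
\end{equation}
where $\simeq$ denotes equality up to $O(g_s^2)$. With $\partial_\alpha=\partial/\partial x_\alpha$ we have
\begin{equation}\label{eq:derivs}
\partial_\alpha G=Gb_\alpha^\dagger G\,,\qquad\bar\partial_\alpha G=Gb_\alpha G\,,
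\end{equation}
and the same formulae hold for $\tG$. Derivatives of words are thus sums of words, so every $x$ derivative of the error in (\ref{eq:factor}) is also $O(g_s^2)$. We include this in the meaning of $\simeq$.

\subsection{The metric in terms of traces}

Introduce the $2\times2$ matrices
\begin{equation}
g_{\alpha\beta}=\partial_\alpha\bar\partial_\beta u_N\,,\qquad R_{\alpha\beta}=\ev{Gb_\alpha^\dagger Gb_\beta}\,,\qquad Q_{\alpha\beta}=\ev{Gb_\alpha^\dagger\tG b_\beta}\,.
\end{equation}
Both $R$ and $Q$ are positive semidefinite. Differentiating $\bar\partial_\beta u_N=x_\beta-\ev{Gb_\beta}$ gives
\begin{equation}\label{eq:gR}
g=\Phi_N1_2-R\,.
\end{equation}

There is a second expression for $g$, which uses commutativity. Because $[b_1,b_2]=0$, the sequence
\begin{equation}
0\to\C^N\xrightarrow{\ \binom{b_1}{b_2}\ }\C^{2N}\xrightarrow{\ (-b_2,\;b_1)\ }\C^N\to0
\end{equation}
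is a complex. It is exact, since $\Delta$ and $\tD$ are invertible. The orthogonal projectors onto the image of the first map and onto the image of the adjoint of the second therefore sum to the identity:
\begin{equation}\label{eq:koszul}
b_\beta Gb_\alpha^\dagger+\epsilon_{\beta\gamma}\epsilon_{\alpha\delta}\,b_\gamma^\dagger\tG b_\delta=\delta_{\alpha\beta}\,.
\end{equation}
Multiply by $G$ and take the averaged trace. Together with (\ref{eq:gR}) this gives
\begin{equation}\label{eq:gQ}
g=1+\adj Q\,,\qquad\text{or equivalently}\qquad\adj g=1+Q\,,
\end{equation}
where $\adj$ is the adjugate, so that $g\adj g=\det g$. In particular $k_N\geq k_0$.

The trace of (\ref{eq:koszul}) on the Greek indices yields a conserved current. Let $J_\alpha=\ev{\tG b_\alpha G}$. From (\ref{eq:derivs}),
\begin{equation}\label{eq:conserved}
\partial_\alpha J_\alpha=\ev{\tG\,(b_\alpha^\dagger\tG b_\alpha-2+b_\alpha Gb_\alpha^\dagger)\,G}=0\,.
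\end{equation}
All the identities in this subsection are exact at finite $N$.

\subsection{The loop equation}

For a constant matrix $e$, consider the holomorphic vector field $\delta B_\alpha=[e,B_\alpha]$, $\delta B_\alpha^\dagger=0$. Its real and imaginary parts preserve $\nu$, so $\langle\delta F\rangle=\langle F\,\delta S\rangle$. We have $\delta S=\Tr(e\mu)/g_s$, and $\mu=\tD-\Delta$.

The variation of a word has the form $\delta w=\sum\pm\,w'e\,w''$. Take $F=w_{IJ}$, let $e$ be the matrix unit in position $IJ$, and sum over $I$ and $J$. The result is
\begin{equation}\label{eq:loop}
\ev{w\mu}=\sum\pm\langle\tau(w')\tau(w'')\rangle\simeq\sum\pm\ev{w'}\,\ev{w''}\,.
\end{equation}
The variations that we need are
\begin{align}
\delta\tG&=-\tG e+\tG b_\gamma\,e\,b_\gamma^\dagger\tG\,,\nonumber\\
\delta(b_\alpha G)&=e\,b_\alpha G-b_\alpha Gb_\gamma^\dagger\,e\,b_\gamma G\,,\\
\delta G&=eG-Gb_\gamma^\dagger\,e\,b_\gamma G\,.\nonumber
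\end{align}
Choose $w=\tG YG$ with $Y=b_\alpha GW$, where $W$ is either $1$ or $b_\beta^\dagger$, so that $\delta W=0$. Since $G\mu\tG=G-\tG$, equation (\ref{eq:loop}) reads
\begin{align}
\ev{YG}-\ev{\tG Y}\simeq{}&-\ev{\tG}\,\ev{YG}+\ev{\tG b_\gamma}\,\ev{b_\gamma^\dagger\tG YG}\nonumber\\
&+\ev{\tG}\,\ev{YG}-Q_{\gamma\alpha}\,\ev{b_\gamma GWG}\nonumber\\
&+\ev{\tG Y}\,\ev G-\ev{\tG YGb_\gamma^\dagger}\,\ev{b_\gamma G}\,.
\end{align}
The first and third terms on the right cancel. Transposition reverses a word and exchanges $G$ with $\tG$, so $\ev{\tG b_\gamma}=\ev{b_\gamma G}$, and the second and sixth terms cancel too. We are left with
\begin{equation}\label{eq:master}
\Phi_N\,\ev{\tG b_\alpha GW}\simeq\ev{b_\gamma GWG}\,(1+Q)_{\gamma\alpha}\,.
\end{equation}

For $W=b_\beta^\dagger$ this says that $\Phi_NQ\simeq R(1+Q)$. By (\ref{eq:gR}) it follows that $g(1+Q)\simeq\Phi_N1_2$, and then (\ref{eq:gQ}) gives
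\begin{equation}\label{eq:MA}
\det g\simeq\Phi_N\,.
\end{equation}
For $W=1$ we use $\ev{b_\gamma GG}=\bar\partial_\gamma\Phi_N$ and $\Phi_N\geq1$ to find
\begin{equation}\label{eq:gradient}
J_\alpha\simeq(\adj g)_{\gamma\alpha}\,\bar\partial_\gamma\log\Phi_N\,.
\end{equation}
Any complex Hessian satisfies $\partial_\alpha(\adj g)_{\gamma\alpha}=0$. Taking the divergence of (\ref{eq:gradient}) and using (\ref{eq:conserved}), (\ref{eq:MA}) and $\det g\geq1$, we conclude that
\begin{equation}\label{eq:scalar}
(g^{-1})_{\gamma\alpha}\,\partial_\alpha\bar\partial_\gamma\log\det g\simeq0\,.
\end{equation}
The left hand side is a constant multiple of the scalar curvature of $k_N$.

\section{Blowups and D1 brane charge}\label{global}

\subsection{Near a stack of branes}

Consider the stack at $p_1$, and place it first in the ordering. A neighbourhood of $E_1$ in $M$ is covered by the chart
\begin{equation}
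x=p_1+t\,(1,\zeta)\,,\qquad|\zeta|<2\,,\quad t\text{ small}\,,
\end{equation}
and a similar chart with the two coordinates exchanged. In the triangular form (\ref{eq:triangular}), the first block column of $b$ is divisible by $t$. We can write
\begin{equation}
b=c(t,\zeta)\,\diag(t\,1_{N_1},1_{N-N_1})\,,
\end{equation}
where $c$ has the same strictly triangular part $T$ as $B$. Its diagonal blocks are $-(1,\zeta)$ and $p_j-x$ for $j\geq2$, and these are bounded away from zero. Therefore
\begin{equation}\label{eq:local}
u_N-g_sN_1\log|t|^2=|x|^2+\langle\tau(\log c^\dagger c)\rangle\,.
\end{equation}
By (\ref{eq:inverse}) and (\ref{eq:moments}), the right hand side is smooth across $t=0$, and it and each of its derivatives are bounded uniformly in the planar limit. So $k_N$ extends smoothly over $E_1$. Equation (\ref{eq:local}) also shows that $u_N-g_sN_1\log|x-p_1|^2$ is a smooth function near the whole of $E_1$. Hence
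\begin{equation}\label{eq:area}
\int_{E_1}k_N=g_sN_1\int_{\CP^1}i\partial\bar\partial\log(1+|\zeta|^2)=2\pi g_sN_1\,.
\end{equation}

We should check that $k_N$ is positive at points of $E_1$. There $k_0$ vanishes only in the direction $\partial_\zeta$. The form $i\partial\bar\partial\log\det c^\dagger c$ is the pullback of the K\"ahler form of the Grassmannian under the holomorphic map $(t,\zeta)\mapsto\operatorname{im}c$. It is semipositive, and vanishes along $\partial_\zeta$ only if $\operatorname{im}\partial_\zeta c\subset\operatorname{im}c$. At $t=0$ the image of $\partial_\zeta c$ is $(0,1)\otimes\C^{N_1}$, whereas by triangularity $\operatorname{im}c$ meets $\C^2\otimes\C^{N_1}$ in $(1,\zeta)\otimes\C^{N_1}$. Thus $k_N>0$.

\subsection{Far from the branes}

Let $\rho=\max|p_i|$ and take $|x|\geq2\rho+1$. Write $b_s$ and $G_s$ for the matrices formed from $sB$ in place of $B$. Differentiating in $s$ gives
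\begin{equation}
\tau(\log\Delta)-g_sN\log|x|^2=2\operatorname{Re}\int_0^1ds\;\tau(G_s\,b_{s\alpha}^\dagger B_\alpha)\,.
\end{equation}
Apply (\ref{eq:inverse}) with $d=|x|/2$. Up to polynomials in $\|B\|$, the norm of $G_s$ is at most $|x|^{-2}$ and that of $b_s$ is at most $|x|$. By (\ref{eq:derivs}), each $x$ derivative lowers the total power of $|x|$ by one. Averaging with (\ref{eq:moments}), we find
\begin{equation}\label{eq:infinity}
\left|\nabla^j\left(u_N-|x|^2-g_sN\log|x|^2\right)\right|\leq C_j\,|x|^{-1-j}\,.
\end{equation}
So $k_N$ is asymptotically flat, uniformly in the planar limit. This completes the proof of part (i).

\subsection{The planar limit}

We now have uniform bounds on all derivatives of the local potentials, on every compact subset of $M$. By the Arzel\`a--Ascoli theorem, any sequence satisfying (\ref{eq:planar}) has a subsequence along which they converge smoothly. Let $u$ and $k$ be the limits. The form $k$ is smooth and semipositive on $M$. It is asymptotically flat by (\ref{eq:infinity}) and has periods $2\pi a_i$ by (\ref{eq:area}). Away from the $E_i$ we have $k\geq k_0$. There (\ref{eq:MA}) shows that $\Phi_N$ converges to $\Phi=k^2/k_0^2$, and (\ref{eq:scalar}) shows that $k$ is scalar-flat.

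The limit does not degenerate on the exceptional curves. If $v$ is a unit eigenvector of $B$ with eigenvalue $p_1$, then $v^\dagger Gv\geq(v^\dagger\Delta v)^{-1}=|x-p_1|^{-2}$. Summing over an orthonormal basis of this eigenspace gives
\begin{equation}
\Phi\geq\frac{a_1}{|x-p_1|^2}=\frac{a_1}{|t|^2(1+|\zeta|^2)}\,.
\end{equation}
Since $\sigma=t\,dt\wedge d\zeta$, the volume form $k^2=2\Phi\,\sigma\wedge\bar\sigma$ is bounded away from zero as $t\to0$. Thus $k$ is K\"ahler on all of $M$, and scalar-flat by continuity.

To see that the limit does not depend on the subsequence we use the following result, which we state for our setting.

\vspace{0.2cm}
\noindent{\bf Theorem (\cite{yao}, Theorem C):} {\it Let two scalar-flat K\"ahler forms on the complex surface $M$ approach the same Euclidean metric at infinity. Suppose that the $j$th derivatives of the differences are $O(|x|^{-\delta-j})$ for all $j\geq0$, with $\delta>1$. If the forms are cohomologous, they are equal.}
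\vspace{0.2cm}

Our limits have $\delta=2$, and a class in $H^2(M,\mathbb{R})$ is determined by its periods on the $E_i$. So all subsequences give the same $k$. Two limits $u$ then differ by a pluriharmonic function on $M$, which decays by (\ref{eq:infinity}) and hence vanishes. This proves part (ii).

\subsection{The volume form and its periods}

A point of the twistor space $Z$ is a complex structure on a tangent space of $M$, compatible with the metric and orientation \cite{ahs}. It is determined by its $(2,0)$-forms, which make up a null line in the space of complex self-dual 2-forms. Away from the $E_i$ this space is spanned by $\sigma$, $k$ and $\bar\sigma$. Because $k^2=2\Phi\,\sigma\wedge\bar\sigma$, the null lines are spanned by
\begin{equation}
\Sigma=\frac\sigma\lambda-ik+\lambda\Phi\,\bar\sigma\,.
\end{equation}
The parameter $\lambda$ is holomorphic along each fibre, with $D$ at $\lambda=0$ and $\bar D$ at $\lambda=\infty$.

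The Levi-Civita connection satisfies $\nabla k=0$ and $\nabla\sigma=-\partial\log\Phi\otimes\sigma$. Its horizontal subspaces in $Z$ are therefore annihilated by
\begin{equation}
\eta=\frac{d\lambda}\lambda+\partial\log\Phi\,.
\end{equation}
It follows that $\Omega=\eta\wedge\Sigma/4\pi^2$ is a nonvanishing $(3,0)$-form off $D\cup\bar D$. It extends over the fibres above the $E_i$. To see this, use $\sigma/\lambda$ to identify $Z\setminus(D\cup\bar D)$, as a smooth manifold, with the canonical bundle $K_M$ minus its zero section. Then $-\eta$ is the connection form of $K_M$, and $\Sigma$ is built from $k$, the tautological 2-form and its norm.

Direct differentiation gives $d\Sigma=\eta\wedge(-\sigma/\lambda+\lambda\Phi\bar\sigma)$, so that
\begin{equation}
d(\eta\wedge\Sigma)=d\eta\wedge\Sigma=i\partial\bar\partial\log\Phi\wedge k=0\,.
\end{equation}
The last equality is the limit of the loop equation (\ref{eq:scalar}). Hence $\Omega$ is holomorphic off $D\cup\bar D$. Its norm grows as the inverse square of the distance to these divisors, so it has double poles there. The form considered in \cite{hp} has the same divisor. The ratio of the two is a holomorphic function on $Z$, and so is constant.

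Finally, $K_M$ restricts to $\cO(-1)$ on $E_i$, and its unit circle bundle over $E_i$ is a three-sphere $S^3_i$. Forms of type $(2,0)$ and $(0,2)$ on $M$ vanish along $E_i$, so only the middle term of $\Sigma$ contributes to the period. Orienting the circles by $\arg\lambda$, we obtain
\begin{equation}
\int_{S^3_i}\Omega=\frac1{2\pi}\int_{E_i}k=a_i=\lim g_sN_i\,.
\end{equation}
This proves part (iv). The first equality is the relation found in \cite{hp}. The remaining ones identify the period with the number of branes from which the geometry was built.

\section{Collinear branes and LeBrun's metrics}\label{collinear}

When the points are collinear the matrix integral can be done, which provides an independent check of the loop equations. Write $x=(z,y)$ and $p_j=(z_j,0)$, and suppose that $y$ and $d_j=|z-z_j|$ are nonzero. Then $B_2=0$ and $\Delta=b_1^\dagger b_1+|y|^2$. In (\ref{eq:triangular}), the $jl$ block of $T\equiv T_1$ is $(z_l-z_j)h_{jl}$ plus terms involving blocks of $h$ nearer to the diagonal. The map $h\mapsto T$ is thus a bijection with constant Jacobian, and the entries of $T$ are independent complex Gaussians of variance $g_s$.

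In (\ref{eq:probe}) change variables to $\chi=b_1\xi$. We get
\begin{equation}
\frac{\cZ_{N+1}}{\cZ_N}=e^{-|z|^2/g_s}\prod_jd_j^{-2N_j}\;\Big\langle e^{-|y|^2(1+|\xi|^2)/g_s}\Big\rangle_{T,\chi}\,,
\end{equation}
where the entries of $\chi$ are also independent Gaussians of variance $g_s$. Following \cite{bd}, solve for $\xi$ by back substitution:
\begin{equation}
(z_j-z)\,\xi_j=\chi_j-\sum_{l>j}T_{jl}\,\xi_l\,.
\end{equation}
Given the later block rows, the right hand side is a Gaussian vector in $\C^{N_j}$ whose entries have variance $g_s(1+\sum_{l>j}|\xi_l|^2)$. Hence $1+|\xi|^2=\prod_j(1+r_j)$, where the $d_j^2r_j/g_s$ are independent Gamma variables of shape $N_j$. This gives the exact formula
\begin{equation}
\frac{\cZ_{N+1}}{\cZ_N}=\int\prod_j\frac{r_j^{N_j-1}dr_j}{g_s^{N_j}\,\Gamma(N_j)}\;\exp\left[-\frac1{g_s}\Big(|z|^2+|y|^2\prod_j(1+r_j)+\sum_jd_j^2r_j\Big)\right]\,.
\end{equation}
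By part (iii) of the theorem and Laplace's method,
\begin{equation}\label{eq:lebrunpot}
u=|z|^2+\min_{r_j>0}\Big[|y|^2\prod_j(1+r_j)+\sum_j\big(d_j^2r_j-a_j\log r_j\big)\Big]+\sum_j(a_j\log a_j-a_j)\,.
\end{equation}

The bracket is proper and strictly convex in the $\log r_j$. At its minimum
\begin{equation}\label{eq:saddle}
\frac{q^2r_j}{1+r_j}+d_j^2r_j=a_j\,,\qquad\text{where}\quad q^2\equiv|y|^2\prod_j(1+r_j)=\frac{\partial u}{\partial\log|y|^2}\,.
\end{equation}
We use $z$ and $q$ as coordinates. Solving the quadratic equation for $r_j$ and differentiating at fixed $z$, we find
\begin{equation}
-\frac{\partial\log(1+r_j)}{\partial\log q^2}=\frac12\left(\frac{q^2+d_j^2+a_j}{\sqrt{(q^2+d_j^2+a_j)^2-4a_jq^2}}-1\right)\,.
\end{equation}
Therefore
\begin{equation}
V\equiv\frac{\partial\log|y|^2}{\partial\log q^2}=1+\sum_j\frac1{e^{2\ell_j}-1}\,,\qquad\cosh\ell_j=\frac{q^2+d_j^2+a_j}{2q\sqrt{a_j}}\,.
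\end{equation}
Here $\ell_j$ is the distance from $(z,q)$ to $(z_j,\sqrt{a_j})$ in the upper half space model of hyperbolic three-space, and $V$ is one plus a sum of Green's functions.

The form of $\Delta$ shows that $\Phi=\partial u/\partial|y|^2=q^2/|y|^2$. In the coordinates $(z,\log y)$ the Hessian of $u$ therefore has determinant $q^2$, while its last diagonal entry is $q^2/V$. Completing the square gives
\begin{equation}
ds^2=V\,(|dz|^2+dq^2)+\frac{q^2}V\,\theta^2\,,\qquad\theta=V\operatorname{Im}\partial\log q^2\,.
\end{equation}
This is LeBrun's metric \cite{lebrun}, whose twistor space was studied in \cite{hp}. A stack of $N_j$ branes has become a hyperbolic monopole at height $\sqrt{g_sN_j}$.

\section{Conclusions and discussion}\label{concl}

We have shown that a Gaussian integral over commuting matrices produces the scalar-flat K\"ahler blowups of $\C^2$ at arbitrary distinct points and with arbitrary areas. The eigenvalues are the positions of the blowups, and their multiplicities give the K\"ahler moduli. In this model the quantisation anticipated in \cite{hp} has a simple origin: $\det\Delta$ vanishes at $p_i$ to order $2N_i$.

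The formula also gives information about the metrics themselves. From (\ref{eq:gQ}) and (\ref{eq:inverse}) we have
\begin{equation}
k\geq k_0\,,\qquad u\geq|x|^2+\sum_ia_i\log|x-p_i|^2\,.
\end{equation}
So the blowdown map does not increase distances, and the superposition of Burns potentials is a lower bound for the true potential. Moreover, the constants in section \ref{loop} depend on the distance from $x$ to the stacks, but not on the distances between stacks. The metrics therefore remain under uniform control away from the branes when centres collide.

At finite $N$ the scalar curvature is at most of order $g_s^2$, which is the order expected of a closed string loop. It would be interesting to compare this term with the one loop effective action for the K\"ahler potential in the framework of \cite{cps}. Such a comparison would require a derivation of our measure from the worldvolume theory.

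We have worked throughout with the meromorphic form on the bosonic twistor space. The extension to super Calabi--Yau manifolds, and to foam that is not K\"ahler, is not addressed here.

\appendix

\section{Triangular pairs}\label{inverse}

Here we prove (\ref{eq:inverse}). Let $\kappa=(\kappa_1,\kappa_2)$ be the $N\times2N$ matrix with $\kappa_\alpha$ block diagonal, having blocks $\bar q_{j\alpha}/|q_j|$. Then $\kappa\kappa^\dagger=1$, and so $c^\dagger c\geq(\kappa c)^\dagger(\kappa c)$. The square matrix $\kappa c=|q|+\kappa T$ is block upper triangular, where $|q|$ denotes the diagonal matrix with blocks $|q_j|$. This gives the bound on the determinant. As there are only $n$ blocks,
\begin{equation}
(\kappa c)^{-1}=\sum_{m=0}^{n-1}\big(-|q|^{-1}\kappa T\big)^m\,|q|^{-1}\,.
\end{equation}
The norm of this matrix is at most $d^{-1}(1+\|T\|/d)^{n-1}$, which gives the bound on the inverse. In the applications, $\|T\|\leq\|B\|+\rho$ with $\rho=\max|p_i|$.

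\section{The size of the matrices}\label{size}

In this appendix we prove (\ref{eq:moments}). The argument uses the hermitian matrix
\begin{equation}
H=B_\alpha B_\alpha^\dagger-2B_\alpha^\dagger B_\alpha\,.
\end{equation}
Invariance of the measure makes a large eigenvalue of $H$ unlikely, while triangularity shows that $B$ cannot be large unless $H$ has one.

Fix a unit vector $v$. Let $h$ act as $2^{-1/2}$ on $v$ and as the identity on $v^\perp$. Conjugation by $h$ rescales one row and one column of each $B_\alpha$, and
\begin{equation}
g_s\big[S(B)-S(hBh^{-1})\big]=\tfrac12v^\dagger Hv+\tfrac12\sum_\alpha|v^\dagger B_\alpha v|^2\,.
\end{equation}
Since $\nu$ is invariant, $e^{S(B)-S(hBh^{-1})}$ has average one. Thus
\begin{equation}\label{eq:Hv}
\big\langle e^{v^\dagger Hv/2g_s}\big\rangle\leq1\,.
\end{equation}

Next let $\Upsilon$ be the largest eigenvalue of $H$, and put $B$ in the form (\ref{eq:triangular}). Let $\Pi_j$ be the orthogonal projector onto the first $j$ blocks, and set $\beta_j=\|B\Pi_j\|$. We have $\beta_1\leq\rho$, and testing $H$ on the first block gives $\Upsilon\geq-2\rho^2$. For a unit vector $v$ in the image of $\Pi_j$,
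\begin{equation}
\sum_\alpha|B_\alpha^\dagger v|^2\leq2\beta_j^2+\Upsilon\,,
\end{equation}
so $\|\Pi_jB_\alpha\|^2\leq2\beta_j^2+\Upsilon$ for each $\alpha$. On the image of $\Pi_{j+1}$ we have the orthogonal decomposition $B_\alpha=\Pi_jB_\alpha+p_{j+1,\alpha}(1-\Pi_j)$. It follows that
\begin{equation}
\beta_{j+1}^2\leq4\beta_j^2+2\Upsilon+\rho^2\,.
\end{equation}
By induction $\beta_j^2\leq6^{j-1}(\Upsilon+3\rho^2)$. With $\varepsilon=6^{-n}$ we obtain
\begin{equation}
\Upsilon\geq\varepsilon\|B\|^2-3\rho^2\,.
\end{equation}

Now average (\ref{eq:Hv}) over the unit sphere in $\C^N$. Let $v_0$ be a top unit eigenvector of $H$. The vectors with $|v_0^\dagger v|^2\geq1-\varepsilon/6$ make up a fraction $(\varepsilon/6)^{N-1}$ of the sphere. Since $H\geq-2\|B\|^2$, these vectors satisfy $v^\dagger Hv\geq\frac12\varepsilon\|B\|^2-3\rho^2$. Therefore
\begin{equation}\label{eq:tail}
\big\langle e^{\varepsilon\|B\|^2/4g_s}\big\rangle\leq e^{C/g_s}\,,\qquad C=\tfrac32\rho^2+g_sN\log(6/\varepsilon)\,.
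\end{equation}
For $r^2\geq8C/\varepsilon$, the probability that $\|B\|>r$ is then at most $e^{-\varepsilon r^2/8g_s}$. As $g_s\leq g_sN$ is bounded, (\ref{eq:moments}) follows.

\section{Fluctuations and the probe action}\label{fluct}

We use H\"ormander's estimate in the following form (\cite{hormander}; \cite{demailly}, chapter VIII, section 6). Let $\gamma$ be a K\"ahler form on a Stein manifold of dimension $m$, and let $\varphi$ be a smooth function with $i\partial\bar\partial\varphi\geq\gamma/g_s$. If $\beta$ is a $\bar\partial$-closed $(m,1)$-form in $L^2(e^{-\varphi})$, then $\beta=\bar\partial\psi$ for an $(m,0)$-form $\psi$ with
\begin{equation}
\int|\psi|^2e^{-\varphi}\,dV_\gamma\leq g_s\int|\beta|^2e^{-\varphi}\,dV_\gamma\,.
\end{equation}

Apply this on $\cC$, with $\gamma=i\Tr\,dB_\alpha\wedge dB_\alpha^\dagger$, $\varphi=S$ and $\beta=\bar\partial f\wedge\Theta$. Write $\psi=f_0\Theta$. As $|\Theta|^2dV_\gamma$ is a constant multiple of $d\nu$, we learn that $f-f_0$ is holomorphic and
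\begin{equation}
\langle|f_0|^2\rangle\leq g_s\langle|\bar\partial f|^2\rangle\,.
\end{equation}
If $f$ is $U(N)$ invariant, both properties survive averaging $f_0$ over $U(N)$. Then $f-f_0$ is holomorphic and $U(N)$ invariant. It is therefore invariant under $GL(N,\C)$, and so is constant on $\cC$. Thus $\Var f\leq\langle|f_0|^2\rangle$, which proves (\ref{eq:variance}). The same proof works if a smooth, $U(N)$ invariant, plurisubharmonic function is added to $S$.

We can now prove part (iii) of the theorem. Fix $x$, at distance $d>0$ from the nearest $p_i$, and let $f=\log\det\Delta$. By the Cauchy--Binet formula, $\det\Delta$ is a sum of squared moduli of polynomials in $B$. So $f$ is plurisubharmonic in $B$, and (\ref{eq:variance}) holds for the averages $\langle\cdot\rangle_s$ with action $S+sf$, where $0\leq s\leq1$.

From (\ref{eq:inverse}) we have
\begin{equation}
2N\log d\leq f\leq2N\log(\|B\|+|x|)\,.
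\end{equation}
Together with (\ref{eq:moments}) and Jensen's inequality, this bounds the relative density $e^{-sf}/\langle e^{-sf}\rangle$ by $e^{C'/g_s}$. So (\ref{eq:tail}) holds for $\langle\cdot\rangle_s$ with a larger constant, and hence so does (\ref{eq:moments}). The gradient of $f$ with respect to $\bar B_\alpha$ is $b_\alpha G$, which gives $|\bar\partial f|^2\leq\Tr G$. Consequently
\begin{equation}
0\leq\frac{d^2}{ds^2}\log\langle e^{-sf}\rangle=\Var_sf\leq\langle\tau(G)\rangle_s\leq C''\,.
\end{equation}
Integrating twice, $\log\langle e^{-f}\rangle=-\langle f\rangle+O(1)$. Equation (\ref{eq:probe}) then gives
\begin{equation}
-g_s\log\frac{\cZ_{N+1}(x)}{\cZ_N}=u_N(x)+O(g_s)\,,
\end{equation}
and part (iii) follows from part (ii).

\begin{thebibliography}{99}

\bibitem{hawking} S.~W.~Hawking, ``Spacetime foam,'' Nucl.\ Phys.\ B {\bf 144} (1978) 349.

\bibitem{inov} A.~Iqbal, N.~Nekrasov, A.~Okounkov and C.~Vafa, ``Quantum foam and topological strings,'' hep-th/0312022.

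\bibitem{witten} E.~Witten, ``Perturbative gauge theory as a string theory in twistor space,'' hep-th/0312171.

\bibitem{nov} N.~Nekrasov, H.~Ooguri and C.~Vafa, ``S-duality and topological strings,'' hep-th/0403167.

\bibitem{hp} S.~A.~Hartnoll and G.~Policastro, ``Spacetime foam in twistor string theory,'' hep-th/0412044.

\bibitem{pontecorvo} M.~Pontecorvo, ``On twistor spaces of anti-self-dual Hermitian surfaces,'' Trans.\ Amer.\ Math.\ Soc.\ {\bf 331} (1992) 653.

\bibitem{lebrun} C.~LeBrun, ``Explicit self-dual metrics on $\CP_2\#\cdots\#\CP_2$,'' J.\ Diff.\ Geom.\ {\bf 34} (1991) 223.

\bibitem{cps} K.~Costello, N.~M.~Paquette and A.~Sharma, ``Burns space and holography,'' arXiv:2306.00940.

\bibitem{bg} K.~Budzik and D.~Gaiotto, ``Twisted holography without conformal symmetry,'' arXiv:2211.01419.

\bibitem{heuveline} S.~Heuveline, ``Celestial chiral algebras and self-dual gravity,'' arXiv:2507.00772.

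\bibitem{lebrunbimer} C.~LeBrun, ``Twistors, K\"ahler manifolds, and bimeromorphic geometry.~I,'' J.\ Amer.\ Math.\ Soc.\ {\bf 5} (1992) 289.

\bibitem{ap} C.~Arezzo and F.~Pacard, ``Blowing up and desingularizing constant scalar curvature K\"ahler manifolds,'' Acta Math.\ {\bf 196} (2006) 179.

\bibitem{yao} Q.~Yao, ``Uniqueness of scalar-flat ALE K\"ahler metrics,'' arXiv:2611.03736.

\bibitem{dv} R.~Dijkgraaf and C.~Vafa, ``Matrix models, topological strings, and supersymmetric gauge theories,'' hep-th/0206255.

\bibitem{adhm} M.~F.~Atiyah, V.~G.~Drinfeld, N.~J.~Hitchin and Yu.~I.~Manin, ``Construction of instantons,'' Phys.\ Lett.\ A {\bf 65} (1978) 185.

\bibitem{bn} H.~W.~Braden and N.~A.~Nekrasov, ``Space-time foam from non-commutative instantons,'' hep-th/9912019.

\bibitem{berndtsson} B.~Berndtsson, ``Prekopa's theorem and Kiselman's minimum principle for plurisubharmonic functions,'' Math.\ Ann.\ {\bf 312} (1998) 785.

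\bibitem{cordero} D.~Cordero-Erausquin, ``On Berndtsson's generalization of Pr\'ekopa's theorem,'' Math.\ Z.\ {\bf 249} (2005) 401.

\bibitem{bd} P.~Bourgade and G.~Dubach, ``The distribution of overlaps between eigenvectors of Ginibre matrices,'' arXiv:1801.01219.

\bibitem{mccarthy} J.~E.~McCarthy, ``Random commuting matrices,'' arXiv:2305.20029.

\bibitem{ahs} M.~F.~Atiyah, N.~J.~Hitchin and I.~M.~Singer, ``Self-duality in four-dimensional Riemannian geometry,'' Proc.\ Roy.\ Soc.\ Lond.\ A {\bf 362} (1978) 425.

\bibitem{hormander} L.~H\"ormander, ``$L^2$ estimates and existence theorems for the $\bar\partial$ operator,'' Acta Math.\ {\bf 113} (1965) 89.

\bibitem{demailly} J.-P.~Demailly, {\it Complex Analytic and Differential Geometry}, Institut Fourier, Grenoble (2012).

\end{thebibliography}

\end{document}
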